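# Rogers' covering bound is asymptotically sharp

Claude

*Autonomous unpublished manuscript*

**Abstract.** Rogers proved in 1957 that every convex body in $\mathbb R^n$ covers space by translates with density at most $(1+o(1))\,n\ln n$. We construct origin-symmetric convex bodies for which every translative covering has density at least $(1-o(1))\,n\ln n$. This determines the worst-case covering density asymptotically. It also shows that in high dimensions the ball misses being the worst shape for translative covering by a factor of at least $2-o(1)$.

## 1. Introduction

For a convex body $K\subset\mathbb R^n$ of volume $|K|$, let
$$\theta_T(K)=\inf_{X+K=\mathbb R^n}\ |K|\,\limsup_{R\to\infty}\frac{\#(X\cap[-R,R]^n)}{(2R)^n}.$$
Let $\theta_L(K)\ge\theta_T(K)$ be the same infimum over lattices. How badly can a convex body cover, and is the ball the worst one? The best known results are as follows.

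* For lattice coverings by symmetric bodies, Kallus [K] showed that the ball is a local pessimum for $n=3$, but not for $n=4,5$.
* Rogers [R] proved $\theta_T(K)\le n\ln n+n\ln\ln n+5n$ for every $K$ and $n\ge3$.
* For the ball, $(e^{-3/2}-o(1))n\le\theta_T(B^n)\le(\frac12+o(1))n\ln n$, by Coxeter, Few and Rogers [CFR] and Dumer [D].
* Li and Liu [LL] constructed symmetric bodies with $\theta_L\ge cn\ln n$. OpenAI [O1] obtained $\theta_T\ge cn\ln n$, and proved [O2] that always $\theta_L\le Cn\ln n$. Here $c>0$ is a small unspecified constant, so these results give no comparison with the ball.

**Theorem.** *There are origin-symmetric convex bodies $K_n\subset\mathbb R^n$ with*
$$\theta_T(K_n)\ge(1-o(1))\,n\ln n .$$

Together with [R] and [D], this gives:

**Corollary.**

1. *$\sup_K\theta_T(K)=(1+o(1))\,n\ln n$, both over all convex bodies and over symmetric ones.*
2. *$\theta_T(K_n)\ge(2-o(1))\,\theta_T(B^n)$. So in all large dimensions the ball is not pessimal for translative covering, even among symmetric bodies.*
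3. *The pessimal lattice covering density of symmetric bodies is at least $(1-o(1))\,n\ln n$.*

We do not determine the density of the ball itself or the sharp upper constant for lattices, and we do not address Kallus's conjecture in dimension three.

**Method.** Following [LL], we cut a body by a Poisson family of constraints and group nearly equal conditions together. Following [O1], we localize and round the centers and take a union bound. Three new ingredients give the constant $1$.

* Our cuts keep each typical point with very small probability. A point then escapes a covering of density $\theta$ with probability about $e^{-\theta}$, with no loss in the exponent.
* We need $n^{(1-o(1))n}$ nearly independent test points, whereas Euclidean separation gives only $n^{n/2}$. We add flat facets, as suggested by the result of Bukh, Gao, Liu, Pikhurko and Sun [B] on *random* coverings by cubes. Cubes can be aligned into a tiling. We prove that no arrangement can align our facets (§3), and then count test points scale by scale (§4).
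* Such cuts carry too little randomness for a union bound over a ball-shaped window. We use a sparse random window that involves many more cuts than centers (§§5–7).

**Tools.** We use the Berry–Esseen, Chernoff and Paley–Zygmund inequalities, and the following standard facts.

* *Gaussian concentration* [Le]. Under the standard Gaussian measure $\gamma_n$, a 1-Lipschitz function exceeds its mean by $t$ with probability at most $e^{-t^2/2}$. Sets at distance at least $t$ satisfy $\gamma_n(A)\gamma_n(B)\le e^{-t^2/4}$.
* *Harris and Mecke* [LP]. Increasing events of a Poisson process $\mathcal P$ of intensity $\mu$ are positively correlated. For $H\ge0$, $\mathbb E\sum_{\omega\in\mathcal P}H(\omega,\mathcal P)=\int\mathbb E H(\omega,\mathcal P\cup\{\omega\})\,d\mu$.
* *Talagrand* [T, Theorem 4.1.1]. Let $A,B$ be events in a finite product of probability spaces. Suppose each $x\in B$ has weights $q_j\ge0$ with $\sum q_j^2\le1$ and $\sum_{j:\,x_j\ne x'_j}q_j\ge t$ for all $x'\in A$. Then $\mathbb P(A)\mathbb P(B)\le e^{-t^2/4}$.

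**Parameters.** Fix $\varepsilon$ with $1/\varepsilon\ge100$ an even integer. For all large $n$ we construct a symmetric $K$ with $\theta_T(K)\ge(1-43\varepsilon)n\ln n$, which proves the theorem. Constants may depend on $\varepsilon$. Put
$$L=\ln n,\quad \Theta=nL,\quad \delta=n^{-\varepsilon},\quad q=\lfloor L\rfloor,\quad s=\lceil L^{100}\rceil,\quad \beta=s^3,\quad \kappa=1/\beta .$$
Thus $s$ and $\beta$ are polylogarithmic, and $\delta$ is smaller than every fixed power of $\kappa$. Define the scales
$$\sigma_l=n^{-1/2+\varepsilon}\delta^{\,l},\qquad g_l=n^{5\varepsilon}\sigma_l,\qquad l_*=\tfrac1{2\varepsilon}-10 .$$
The letter $g$ always denotes one of the $g_l$ with $0\le l<l_*$. For these $l$ we have $\sigma_l\ge n^{-1+12\varepsilon}$ and $g_l\le n^{-1/3}$.

We write $\varphi$ and $\varphi_s$ for the standard Gaussian densities on $\mathbb R$ and $\mathbb R^s$. We often use $|B(0,r\sqrt n)|\le(2\pi er^2)^{n/2}$.

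## 2. A convex potential with many facets

### Normals

For $1\le k\le q$, let $U_k\subset S^{s-1}$ consist of $n^{5k}$ orthonormal bases and their negatives. Put $M_k=\#U_k=2sn^{5k}$ and $U=\bigcup U_k$. The average of $uu^T$ over $U_k$ is $\mathrm{Id}/s$. We require:

* **(U1)** $|\langle u,u'\rangle|\le s^{-2/5}$ for $u,u'\in U$ with $u'\ne\pm u$.
* **(U2)** For each unit vector $b$, at most $2s^3$ vectors $u\in U$ satisfy $|\langle u,b\rangle|\ge s^{-2/5}$.

Independent uniformly random bases work. There are at most $e^{6L^2}$ of them. For fixed $b$, a given basis contains a vector with $|\langle u,b\rangle|\ge s^{-2/5}/2$ with probability at most $2se^{-s^{1/5}/8}\le e^{-L^{19}}$. This gives (U1). The probability that $s^2$ bases contain such a vector is at most $e^{-s^2}$. A union bound over an $(s^{-2/5}/2)$-net of size at most $s^s$ gives (U2).

For $u\in U_k$ define $h_u>0$ by $\varphi(h_u)=\delta^3/(qM_k)$. Then $\sqrt L\le h_u\le4L$ and $\sum_{u\in U}\varphi(h_u)=\delta^3$.

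### The potential

Split $z\in\mathbb R^n$ into $\lfloor n/s\rfloor$ blocks $z_i\in\mathbb R^s$ and fewer than $s$ leftover coordinates. For each triple $\tau=(i,u,g)$ put
$$\Phi_\tau(z)=\beta^{-2}\exp\frac{\langle u,z_i\rangle-h_u}{g},\qquad \Phi(z)=\big(z,(\Phi_\tau(z))_\tau\big).$$
The map $\Phi$ takes values in a Euclidean space $\mathcal H$ of dimension at most $e^{7L^2}$. Define the even convex function
$$V(z)=\tfrac12|\Phi(z)|^2+\beta\sum_\tau\Phi_\tau(z)=:\tfrac12|z|^2+\sum_i\psi(z_i).$$
Let $\Xi=\int e^{-V}$, let $Z$ have density $e^{-V}/\Xi$, and let $V_0=\mathbb EV(Z)$.

Call $u$ *$g$-active* at $z_i$ if $h_u-g\le\langle u,z_i\rangle\le h_u$. In each block that has a $g$-active normal, choose one by a fixed rule. Let $\Pi_g(z)$ be the orthogonal projection of $\mathbb R^n$ onto the span of the chosen normals, each placed in its own block. Put $d_g=\delta^3gn/s$.

Let $\zeta$ be standard Gaussian in $\mathbb R^s$, and let $b_u=\exp(h_u(\langle u,\zeta\rangle-h_u))$. Then $\min(1,\psi(\zeta))\le C\sum_ub_u$ and $\mathbb E\sum_ub_u=\sqrt{2\pi}\,\delta^3$. So the blocks $Z_i$ are independent with density $(1+O(\delta^3))\varphi_se^{-\psi}$. By Cauchy–Schwarz, $\mathbb E|\zeta|^2\min(1,\psi)=O(s\delta^{3/2})$. It follows that
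$$\mathbb P(Z\in A)\le e^{O(\delta^3n)}\gamma_n(A),\qquad \Xi=(2\pi)^{n/2}e^{O(\delta^3n)},\qquad V_0=\tfrac n2+o(\delta n).\tag{1}$$

The normal $u$ is $g$-active at $\zeta$ with probability $p_u=(1+o(1))g\varphi(h_u)$. Conditionally on this event, (U1) gives $\mathbb E\sum_{u'\ne u}b_{u'}=O(\delta^3)$, and $u$ itself contributes $O(1/\beta)$ to $\psi$. So with conditional probability $1-o(1)$, no other normal is active and $\psi=o(1)$. Hence $\operatorname{rank}\Pi_g(Z)$ is binomial with mean $(1+o(1))d_g\ge n^{13\varepsilon}$, and
$$\mathbb P\big(\operatorname{rank}\Pi_g(Z)<(1-\varepsilon)d_g\big)\le e^{-n^\varepsilon}.\tag{2}$$

### The weight

Define
$$\lambda(z)=\beta e^{(V(z)-V_0)/\beta},\qquad w=e^{-\lambda},\qquad W=\int w,\qquad K_0=\{V\le V_0+\beta\}.$$
By (1), $K_0\subset B(0,(1+\delta)\sqrt n)$. If all blocks of $z$ have norm at most $1$, then $V(z)\le|z|^2/2+1$. So $K_0$ contains $s^{-1/2}[-1,1]^n$ and the unit coordinate vectors.

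**Lemma 1.** (a) *We have $W\ge(2\pi e)^{n/2}e^{-o(\delta n)}$ and $\int_{K_0}w=(1-o(1))W$. For measurable $A$ and real $t$,*
$$|A\cap\{V\le V_0+t\}|\le\sqrt n\,We^{\beta+t}\,\mathbb P(Z\in A).\tag{3}$$

(b) *Fix a block $i$, and let $z_{-i}$ denote the other coordinates. There is a function $\tilde w(z)=a(z_{-i})\varphi_s(z_i)\ge0$ such that, for every $z_i$,*
$$\int|w-\tilde we^{-\psi(z_i)}|\,dz_{-i}\le CW\beta^{-1/2}(s+|z_i|^2)\varphi_s(z_i).$$
*In particular $\int|w-\tilde w|=o(W)$.*

*Proof.* Write $w=e^{V_0-\beta}e^{-V}\chi(V-V_0)$, where $\chi(t)=\exp(\beta+t-\beta e^{t/\beta})$. The function $\chi$ is unimodal, is at most $1$, and is at least $1/e$ for $|t|\le\sqrt\beta$.

Let $V_i=|z_i|^2/2+\psi(z_i)$ and $V_{-i}=V-V_i$. By the form of its density, $V_i(Z)$ has variance of order $s$ and third absolute central moment $O(s^{3/2})$. Berry–Esseen therefore applies to $V(Z)$ and $V_{-i}(Z)$, with variance of order $n$ and error $O(\sqrt{s/n})$. In particular
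$$W=\Xi e^{V_0-\beta}\,\mathbb E\chi(V(Z)-V_0)\ge c\sqrt{\beta/n}\;\Xi e^{V_0-\beta}.\tag{4}$$
With (1), this gives the lower bound on $W$. The left side of (3) is at most $\Xi e^{V_0+t}\mathbb P(Z\in A)$. The integral of $w$ outside $K_0$ is at most $\Xi e^{V_0-\beta}\chi(\beta)$, and $\chi(\beta)=e^{(2-e)\beta}$. So (4) proves the rest of (a).

For (b), define $\tilde w$ by $\tilde we^{-\psi(z_i)}=e^{V_0-\beta}e^{-V}\chi(V_{-i}-V_0)$. The variable $V_{-i}(Z)$ lies in any interval of length $r$ with probability $O((r+\sqrt s)/\sqrt n)$. Since $\chi$ is an average of indicators of intervals, shifting its argument by $r$ changes $\chi(V_{-i}(Z)-V_0)$ by $O((r+\sqrt s)/\sqrt n)$ in $L^1$. Take $r=V_i(z_i)$, and use (4) and $\psi e^{-\psi}\le1$. The last assertion follows from $s\beta^{-1/2}\to0$ and $\int\varphi_se^{-\psi}\to1$. ∎

## 3. No arrangement aligns the facets

Call $X\subset\mathbb R^n$ *sparse* if it is $T\mathbb Z^n$-periodic for some $T\in\mathbb N$ and has $\rho$ points per unit volume, where
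$$\rho W\le(1-41\varepsilon)\Theta .$$
Fix a sparse $X$, whose points we call centers. All estimates below are uniform in $X$. Put
$$I(x)=\{c\in X:x-c\in K_0\},\qquad F(x)=\sum_{c\in X}w(x-c).$$
Call $x$ *good* if the following hold at every scale.

* **(G1)** $F(x)\le(1-40\varepsilon)\Theta$.
* **(G2)** $\#I(x)\le e^{3\beta}$. For every $c\in I(x)$, the point $z=x-c$ satisfies $\beta/8\le\lambda(z)\le3\beta$, $\ |z|\ge\sqrt n/2$, and $\operatorname{rank}\Pi_g(z)\ge(1-\varepsilon)d_g$.
* **(G3)** The ball $B(x,(1+2\delta)\sqrt n)$ contains at most $e^{3\delta n}$ centers. For $l<l_*$, the set $x+K_0+[-\sigma_l,\sigma_l]^n$ contains at most $\exp(2\sigma_ln\sqrt s)$ centers.
* **(G4)** $\sum_cw(x-c)\Pi_g(x-c)\preceq\frac{d_g}nF(x)\,\mathrm{Id}+\Delta$ for some $\Delta\succeq0$ with $\operatorname{tr}\Delta\le\varepsilon\Theta d_g$.

Condition (G4) says that the nearby facets of the translates around $x$ point evenly in all directions.

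**Lemma 2.** *A uniform point of $\mathbb R^n/T\mathbb Z^n$ is good with probability at least $\varepsilon-o(1)$.*

*Proof.* We use $\mathbb E\sum_cH(x-c)=\rho\int H$ and Markov's inequality. Condition (G1) has probability at least $\varepsilon$. We show that each of the others has probability $1-o(1)$.

By (3), $\mathbb E\#I(x)\le n^2e^{2\beta}$, and the expected number of centers with $V(x-c)\le V_0-2\beta$ is at most $n^2e^{-\beta}$. By (1)–(3), the expected number of centers in $I(x)$ violating the norm or rank condition is $o(1)$. This gives (G2).

The expected counts in (G3) are at most $e^{(2+o(1))\delta n}$ and $n^2e^{2\beta}(1+\sigma_l\sqrt s)^n$. This gives (G3).

For (G4), fix $g$ and a block $i$, and regard each $u$ as a vector in that block. Function norms refer to the uniform probability measure on the torus. With $\tilde w$ from Lemma 1, put
$$f(x)=\frac1\Theta\sum_c\tilde w(x-c),\qquad A_u(x)=\frac1{\Theta p_u}\sum_c\tilde w(x-c)\,\mathbf 1\{u\text{ is $g$-active at }(x-c)_i\}.$$
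Then $\|A_u\|_1=\|f\|_1\le2$. Write $\operatorname{avg}_u$ for $\frac1q\sum_k\frac1{M_k}\sum_{u\in U_k}$. We claim that on a set $\mathcal X_i$ of probability at least $1-2q/n^2$,
$$\operatorname{avg}_uA_u\,uu^T\preceq\frac fs\,\mathrm{Id}+\mathrm{Err},\qquad \mathrm{Err}\succeq0,\qquad \|\operatorname{tr}\mathrm{Err}\|_1=o(1).\tag{5}$$

This suffices. By Lemma 1(b), the $i$-th block of $\sum_cw\Pi_g$ is bounded by $(1+o(1))\Theta\delta^3g\operatorname{avg}_uA_uuu^T$ plus a positive semidefinite matrix of mean trace $o(\Theta\delta^3g)$. Also $\|\Theta f-F\|_1=o(\Theta)$. Summing over the blocks, on $\bigcap_i\mathcal X_i$, gives (G4) with an error of mean trace $o(\Theta d_g)$.

To prove (5), let $t$ be standard normal and put $\mathsf S_uA(x)=\mathbb E_tA(x+(h_u-t)u)$. In each summand of $A_u$, this operator replaces the profile along $u$ by a mixture of standard Gaussians shifted by at most $g$. Hence
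$$\|\mathsf S_uA_u-f\|_1=O(g).\tag{6}$$

*Step 1: large values of $A_u$ are negligible.* Let $\mathcal X_i$ be the set where $\sum_{u\in U_k}\mathbb E_tf(x-(h_u-t)u)\le n^2M_k$ for all $k$. It has the stated probability by Markov's inequality. For $|t|\le2$, comparing summands gives
$$f(x-(h_u-t)u)\ge c\,gA_u(x)\ge A_u(x)/n .$$
Suppose $x\in\mathcal X_i$, $u\in U_k$ and $A_u(x)>M_k/n$. Then with probability at least $1/2$ over $t$, the value $f(x-(h_u-t)u)$ lies in $\mathcal I_k=[n^{-2}M_k,\,4n^2M_k]$. Translating $x$ and using (6),
$$\mathbb E\big[A_u\mathbf 1_{\mathcal X_i}\mathbf 1\{A_u>M_k/n\}\big]\le2\,\mathbb E\big[(\mathsf S_uA_u)\mathbf 1\{f\in\mathcal I_k\}\big]\le2\,\mathbb E\big[f\,\mathbf 1\{f\in\mathcal I_k\}\big]+O(g).$$
The intervals $\mathcal I_k$ are disjoint. So $\bar A_u=\min(A_u,M_k/n)$ satisfies
$$\operatorname{avg}_u\|(A_u-\bar A_u)\mathbf 1_{\mathcal X_i}\|_1\le4/q+O(g)=o(1).\tag{7}$$

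*Step 2: the remaining oscillations are nearly orthogonal.* Fix $k$, and for $u\in U_k$ let $D_u=\bar A_u-\mathsf S_u\bar A_u$. Then $\|D_u\|_2^2\le\|D_u\|_\infty\|D_u\|_1\le4M_k/n$.

Let $\mathsf P_u$ be convolution with the Gaussian of covariance $s^{-2/3}\mathrm{Id}$ on $u^\perp\subset\mathbb R^s$. The laws $N(0,\mathrm{Id}_{s-1})$ and $N(0,(1+s^{-2/3})\mathrm{Id}_{s-1})$ are $O(s^{-1/6})$ apart in total variation, so $\|\mathsf P_uA_u-A_u\|_1=o(1)$. Since $\mathsf P_u$ preserves integrals and $\mathsf P_u\bar A_u\le\min(\mathsf P_uA_u,M_k/n)$,
$$\|\mathsf P_u\bar A_u-\bar A_u\|_1=2\|(\mathsf P_u\bar A_u-\bar A_u)_+\|_1\le2\|\mathsf P_uA_u-A_u\|_1=o(1).$$

Fix an even Schwartz function $\vartheta$ on $\mathbb R$ with $0\le\hat\vartheta\le1$ and $\hat\vartheta=1$ on $[-1,1]$. Let $\mathsf Q_u$ be convolution along $u$ with $L^{-2}\vartheta(\cdot/L^2)$. Since $h_u\le4L$, the operator $\mathsf Q_u(1-\mathsf S_u)$ has norm $O(1/L)$ on $L^1$. All these convolutions commute. So with $\mathsf T_u=\mathsf P_u(1-\mathsf Q_u)$,
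$$\|D_u-\mathsf T_uD_u\|_1=o(1).\tag{8}$$

Consider the multiplier $\hat{\mathsf T}_u(\xi)\in[0,1]$, where $\xi\in\mathbb R^s$ is the $i$-th block of the frequency. It vanishes unless $|\langle\xi,u\rangle|>L^{-2}$. Its square is at most $e^{-L^4}\le1/M_k$ unless the component of $\xi$ orthogonal to $u$ has norm at most $s^{1/3}L^2$. In the remaining case
$$|\langle\xi,u\rangle|\ge\tfrac12s^{-1/3}L^{-4}|\xi|\ge s^{-2/5}|\xi|.$$
By (U2), $\sum_{u\in U_k}\hat{\mathsf T}_u(\xi)^2\le3s^3$. By Parseval and Cauchy–Schwarz, each entry of $M_k^{-1}\sum_{u\in U_k}(\mathsf T_uD_u)uu^T$ has squared $L^2$ norm at most $12s^3/n$. With (8), the mean trace norm of $\operatorname{avg}_uD_uuu^T$ is therefore $o(1)$.

Finally, $A_u\le(A_u-\bar A_u)+D_u+\mathsf S_uA_u$. Multiply by $uu^T$ and average. Then (6), (7) and Step 2 give (5). ∎

## 4. Few points see the same configuration

**Lemma 3.** *Let $\mathcal Z\subset\mathbb R^n$ and $X_0\subset X$ satisfy $\#\mathcal Z\le e^{4\beta}$ and $\#X_0\le e^n$. Put*
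$$J(x)=\{c\in I(x):|\Phi(x-c)-\Phi(z)|\le\beta^2\text{ for some }z\in\mathcal Z\}.$$
*For $0\le\alpha\le1$, let $\Sigma$ be the set of good $x$ with $I(x)\subset X_0$, $J(x)\ne\emptyset$ and $\sum_{c\in J(x)}w(x-c)\ge\alpha\Theta$. Then*
$$|\Sigma|\le\exp\Big(-\Big(\frac{1+\alpha}2-14\varepsilon\Big)\Theta\Big).$$

*Proof.* Let $N_l$ be the number of cubes of the grid of mesh $\sigma_l$ that meet $\Sigma$. The set $\Sigma$ lies within distance $\beta^2\le\sigma_0\sqrt n$ of $X_0+\mathcal Z$, so $N_0\le C^n$. We show that
$$N_{l+1}\le C^n\delta^{-(1-\alpha+4\varepsilon)n}N_l\qquad(l<l_*).\tag{9}$$
Then $|\Sigma|\le N_{l_*}\sigma_{l_*}^n\le C^n\sigma_0^n\,\delta^{\,l_*(\alpha-4\varepsilon)n}$, which implies the lemma.

Write $\sigma=\sigma_l$, $g=g_l$ and $j=\lceil n^{4\varepsilon}/g\rceil$. For $x\in\Sigma$, abbreviate $\Pi_c=\Pi_g(x-c)$.

*Selecting centers.* We find a list of at most $j$ centers from $J(x)$, repetitions allowed, such that $S=\sum\Pi_c$ has at least $(\alpha-4\varepsilon)n$ eigenvalues $\ge\varepsilon$.

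Start with $S=0$, and put $H=S(\mathrm{Id}+S)^{-1}$. If $\operatorname{tr}H\le(\alpha-3\varepsilon)n$, then (G1), (G2) and (G4) give
$$\sum_{c\in J(x)}w(x-c)\operatorname{tr}\big(\Pi_c(\mathrm{Id}-H)\big)\ge\big((\alpha-\varepsilon)-(\alpha-3\varepsilon)-\varepsilon\big)\Theta d_g=\varepsilon\Theta d_g .$$
So some $c\in J(x)$ has $\operatorname{tr}(\Pi_c(\mathrm{Id}+S)^{-1})\ge\varepsilon d_g$. Adding $\Pi_c$ to $S$ raises $\ln\det(\mathrm{Id}+S)$ by at least $\varepsilon d_g/2$.

This cannot happen $j$ times, because $\ln\det(\mathrm{Id}+S)\le n\ln(1+j)$ while $jd_g\ge n^{1+\varepsilon}/s$. So we reach $\operatorname{tr}H>(\alpha-3\varepsilon)n$. Eigenvalues of $S$ below $\varepsilon$ contribute at most $\varepsilon n$ to $\operatorname{tr}H$, so the list has the required property.

*Counting codes.* Pair each selected center with a point of $\mathcal Z$ witnessing its membership in $J(x)$, and call this list of pairs the *code* of $x$. By (G3), the points of $\Sigma$ in one $\sigma$-cube use at most $\exp(2\sigma n\sqrt s)$ centers. So they have at most $\exp(3j\sigma n\sqrt s)\le e^n$ codes.

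*Points with the same code.* Suppose $x$ and $x+y$ lie in the same $\sigma$-cube and have the same code. For each listed $c$,
$$|\Phi(x+y-c)-\Phi(x-c)|\le2\beta^2 .$$
Let $u$ be $g$-active at $(x-c)_i$. Since $|\langle u,y_i\rangle|\le\sigma\sqrt s\le g$, the coordinate $(i,u,g)$ of this difference has absolute value at least $|\langle u,y_i\rangle|/(2e\beta^2g)$. Hence $y^T\Pi_cy\le C\beta^8g^2$.

Let $\mathcal E$ be the span of the eigenvectors of $S$ with eigenvalue at least $\varepsilon$. Then
$$|\operatorname{proj}_{\mathcal E}y|^2\le Cj\beta^8g^2\le C\beta^8n^{9\varepsilon}\sigma\le n(\delta\sigma)^2 .$$
So all points of the cube with this code lie in a translate of $B_{\mathcal E}(0,\delta\sigma\sqrt n)\times B_{\mathcal E^\perp}(0,\sigma\sqrt n)$. Doubling the radii and comparing volumes shows that this set meets at most $C^n\delta^{-(n-\dim\mathcal E)}$ grid cubes of side $\delta\sigma$. This proves (9). ∎

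## 5. The random body and its test points

A *cut* is a triple $\omega=(\xi,t,r)\in\mathcal H\times\mathbb R\times[0,1]$, and $r$ is its *mark*. Put
$$\Gamma_\omega(z)=\langle\xi,\Phi(z)\rangle+\sum_\tau\Phi_\tau(z)-t,\qquad C(z)=\{\omega:\Gamma_\omega(z)>0\},\qquad C^\pm(z)=C(z)\cup C(-z).$$
Give the cuts the measure
$$\mu=N(0,\kappa\,\mathrm{Id})(d\xi)\otimes\tfrac\beta2e^{t-\kappa V_0}dt\otimes dr .$$

Gaussian integration gives $\mu(C(z))=\lambda(z)/2$. Under $\mu$ conditioned on $C(z)$,
$$\xi=\kappa\Phi(z)+\sqrt\kappa\,G,\tag{10}$$
where $G$ is standard Gaussian, and $\Gamma_\omega(z)$ is an independent exponential variable of mean $1$. From $\min(e^a,e^b)\le e^{(a+b)/2}$ we get
$$\mu(C(z)\cap C(z'))\le\tfrac12\sqrt{\lambda(z)\lambda(z')}\;e^{-\kappa|\Phi(z)-\Phi(z')|^2/8}.\tag{11}$$

A cut is *proper* if $\xi_\tau\ge-1$ for all $\tau$, in which case $\Gamma_\omega$ is convex. By (10), improper cuts form at most an $e^{-\beta/3}$ fraction of any $C(z)$.

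Let $\mathcal P$ be the Poisson process of intensity $\mu$ on the proper cuts in $\bigcup_{z\in K_0}C(z)$, a set of finite measure. Define the compact, convex, origin-symmetric set
$$K=\{z\in K_0:\ \mathcal P\cap C^\pm(z)=\emptyset\}.$$

**Lemma 4.** *With probability at least $e^{-3\beta}$, we have $|K|\ge(1-\varepsilon)W$ and $K$ contains the unit coordinate vectors.*

*Proof.* We have $\mathbb E|K|\ge\int_{K_0}w=(1-o(1))W$, and $|K|\le\sqrt n\,e^{2\beta}W$ by (3). So the volume bound has probability at least $2e^{-3\beta}$. The probability that some coordinate vector is removed is at most $n\beta e^{-\kappa n/3}$. ∎

Now put
$$v=\frac\kappa{1+\kappa},\qquad m=\lfloor e^{vn/2}\rfloor .$$
Fix a base point $x_0$, and write $x=x_0+y$. Let $c\in I(x)$, $\eta\in\{\pm1\}$ and $\omega\in C(\eta(x-c))$. Let $\xi^0$ be the $\mathbb R^n$-component of $\xi$, and define the *anchor* $a=x_0-\eta\xi^0/(1+\kappa)$. Call $\omega$ *admissible for $(y,c,\eta)$* if:

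* **(A1)** $|a-c|\le(1+\delta)\sqrt n$;
* **(A2)** $B(a,(1+\delta)\sqrt n)$ contains at most $e^{3\delta n}$ centers;
* **(A3)** $|y+v(a-c)|\le(1+\delta)\sqrt{v(1-v)n}$.

Call $y$ a *test point* if $x$ is good, $|y|\ge(1-\delta)\sqrt{vn}$, and for all $c\in I(x)$ and both signs $\eta$, at most an $e^{-\sqrt n}$ fraction of $C(\eta(x-c))$ is inadmissible. This notion does not depend on $\mathcal P$.

**Lemma 5.** *Let $y\sim N(0,v\,\mathrm{Id})$.*

(a) *If $x_0$ is independent of $y$ and uniform in $[0,T)^n$, then $y$ is a test point with probability at least $\varepsilon-o(1)$.*

(b) *Fix $x_0$ and a cut $\omega$. The probability that $y$ is a test point and $\omega$ is admissible for some $(y,c,\eta)$ is at most $1/m$.*

*Proof.* (a) Modulo $T\mathbb Z^n$, the point $x$ is uniform and independent of $y$. By Lemma 2 and Gaussian concentration, only the last requirement needs proof. We bound the expected sum of the inadmissible fractions, restricted to good $x$.

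By (1) and (3), $\rho\,\mathbf 1_{K_0}\,dz\le e^{O(\delta^3n)}d\gamma_n$. So this expectation is at most $e^{O(\delta^3n)}$ times the maximum, over $c$, of the probability that $c+z$ is good and one of (A1)–(A3) fails. Here $z$ is standard Gaussian. By (10),
$$a-c=\frac{z-\sqrt\kappa\,G}{1+\kappa}-y$$
with $z,G,y$ independent. This vector is standard Gaussian, and $y+v(a-c)\sim N(0,v(1-v)\mathrm{Id})$. So (A1) and (A3) each fail with probability at most $e^{-\delta^2n/2}$.

By (G3), the points $a$ violating (A2) lie at distance at least $\delta\sqrt n$ from the good points. So one of these two sets has measure at most $e^{-\delta^2n/8}$ under $N(c,\mathrm{Id})$, which is the law of both $a$ and $c+z$.

The expected sum is thus at most $e^{-\delta^2n/9}=o(e^{-\sqrt n})$, and Markov's inequality gives (a).

(b) The cut determines two possible anchors. By (A1) and (A2), there are at most $2e^{3\delta n}$ choices of $(c,\eta)$. For each, (A3) confines $y$ to a ball. At test points the density of $y$ is at most $(2\pi v)^{-n/2}e^{-(1-\delta)^2n/2}$. So the probability is at most
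$$2e^{5\delta n}(1-v)^{n/2}\le2e^{5\delta n-vn/2-v^2n/4}\le1/m .\qquad∎$$

## 6. Certificates for holes

For a set $R$ of proper cuts on which $\mathcal P$ lives, define its *cost* to be $-\ln\mathbb P(\mathcal P\cap R\ne\emptyset)=-\ln(1-e^{-\mu(R)})$.

**Lemma 6.** *Let $y$ be a test point, and write $z_c=x-c$. There is a family of sets of proper cuts, called the targets of $y$, with the following properties.*

1. *Each target has an owner $c\in I(x)$ and consists of cuts admissible for $(y,c,1)$ or $(y,c,-1)$. In particular it lies in $C^\pm(z_c)$.*
2. *If $\mathcal P$ meets every target, then $x\notin X+K$.*
3. *For $J\subset I(x)$, the targets with owners in $J$ have total cost at most $\sum_{c\in J}w(z_c)+\varepsilon\Theta$.*
4. *The targets containing any given cut have total cost at most $2\beta^2$.*

*Proof.* Call $c,c'\in I(x)$ *close* if $\min_\pm|\Phi(z_c)-\Phi(\pm z_{c'})|\le10\beta$. The *weight* of $c$ is $w(z_c)$. Suppose the remaining centers close to some remaining $c$ have total weight at least $\beta^2$. Remove them as a *group* with owner $c$, and repeat for as long as possible, breaking ties by a fixed rule. There are at most $\Theta/\beta^2\le n$ groups. Assign them disjoint intervals of marks, each of length $n^{-2}$, inside $[0,1/n]$.

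*Groups.* The target of a group consists of the proper cuts that have their mark in its interval, are admissible for $(y,c,1)$, and lie in $C^\pm(z_{c'})$ for every member $c'$.

To bound its measure, put $z=z_c$. For a member $c'$, choose $z'=\pm z_{c'}$ so that $b=\Phi(z')-\Phi(z)$ has $|b|\le10\beta$. Under (10),
$$\Gamma_\omega(z')-\Gamma_\omega(z)=\ln\frac{\lambda(z')}{\lambda(z)}-\frac\kappa2|b|^2+\sqrt\kappa\,\langle G,b\rangle .$$
The last term is below $-40\beta$ with probability at most $e^{-8\beta}$. So with probability at least $1/2$ over $G$, the cut is proper and the right side exceeds $-100\beta$ for all members. Independently, $\Gamma_\omega(z)\ge100\beta$ with probability $e^{-100\beta}$. The target therefore has measure at least
$$\frac{\beta}{16n^2}\Big(\tfrac12e^{-100\beta}-e^{-\sqrt n}\Big),$$
and cost at most $101\beta$. All groups together cost $o(\Theta)$.

*Remaining centers.* The target of a remaining center $c$ consists of the proper cuts with mark above $1/n$ that are admissible for $(y,c,1)$ or $(y,c,-1)$ and lie in no $C^\pm(z_{c'})$ with $c'\in I(x)$ not close to $c$.

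By (11) and (G2), the last restriction removes measure at most $6\beta e^{3\beta-12\beta}$, and $\mu(C(z_c)\cap C(-z_c))\le2\beta e^{-\kappa n/8}$. The other restrictions also remove measure $o(1)$. So the target has measure $\lambda(z_c)-o(1)$, and cost $(1+o(1))w(z_c)$.

Properties 1–3 follow. For property 4, a cut with mark at most $1/n$ lies in at most one target. Any other cut lies only in targets whose owners are mutually close remaining centers, and these have total weight below $\beta^2$. ∎

Let $E_y$ be the event that $\mathcal P$ meets every target of $y$, and let $R_y$ be the union of these targets. By (G2), $\mu(R_y)\le e^{4\beta}$.

For two test points $y,y'$, take $\mathcal Z=\{\pm z_c:c\in I(x_0+y)\}$, and let $J=J(x_0+y')$ be as in Lemma 3. Let $\ell(y,y')$ be the total cost of the targets of $y'$ with owners in $J$.

**Lemma 7.** *For test points $y,y'$,*
$$\mathbb P(E_y\cap E_{y'})\le2e^{\ell(y,y')}\,\mathbb P(E_y)\,\mathbb P(E_{y'}),$$
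$$\mathbb E\big[\mathbf 1_{E_y\cap E_{y'}}\,\#(\mathcal P\cap R_y\cap R_{y'})\big]\le e^{4\beta^2}\mu(R_y\cap R_{y'})\,\mathbb P(E_y\cap E_{y'}).$$

*Proof.* By Harris' inequality, deleting targets of total cost $b$ from a family multiplies the probability of meeting all its members by at most $e^b$. The second estimate follows from this, Mecke's formula and property 4.

For the first, delete the targets of $y'$ with owners in $J$. Let $E'$ be the resulting event and $R'$ the union of the remaining targets. Then $\mathbb P(E')\le e^{\ell(y,y')}\mathbb P(E_{y'})$. By (11), the set $O=R_y\cap R'$ has measure at most $e^{7\beta-\beta^3/8}$.

Given $\mathcal P\cap O$, the events $E_y$ and $E'$ are independent. If $\mathcal P\cap O$ has $k$ points, then by property 4 each conditional probability is at most $e^{2\beta^2k}$ times the unconditional one. Averaging over the Poisson variable $k$ gives
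$$\mathbb P(E_y\cap E')\le\exp\big(\mu(O)e^{4\beta^2}\big)\,\mathbb P(E_y)\mathbb P(E')\le2\,\mathbb P(E_y)\mathbb P(E').\qquad∎$$

## 7. A window with few centers

Let $y_1,\dots,y_m$ be independent with law $N(0,(v-\delta^2)\mathrm{Id})$. Put
$$\Omega^-=\bigcup_jB(y_j,2\delta\sqrt n),\qquad \Omega^+=\bigcup_jB(y_j,(1+3\delta)\sqrt n).$$
Then $\Omega^-+K_0\subset\Omega^+$. Given the $y_j$, call a set $Y\subset\Omega^+$ *unlikely* if
$$\#Y\le me^{-\sqrt n}\qquad\text{and}\qquad\mathbb P_{\mathcal P}\big(\Omega^-\subset Y+K\big)\le\exp\big(-me^{-n^{1/3}}\big).$$

**Proposition 8.** *Let $X$ be sparse, and let $x_0$ be uniform in $[0,T)^n$ and independent of the $y_j$. With probability at least $\varepsilon/3$, the set $Y=(X-x_0)\cap\Omega^+$ is unlikely.*

*Proof.* **The number of centers.** The ball of radius $(1+v/2)\sqrt n$ about the origin has volume at most $(2\pi e)^{n/2}e^{vn/2-v^2n/10}$. If $|b|\le(1+3\delta)\sqrt n$, then
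$$\mathbb E|y_j+b|\le\sqrt{(1+v+7\delta)n}\le(1+v/2-v^2/10)\sqrt n .$$
So $y_j+b$ lies outside that ball with probability at most $e^{-v^3n/200}$. By Lemma 1(a), $\rho(2\pi e)^{n/2}\le e^{o(\delta n)}$. Splitting $\Omega^+$ into its parts inside and outside the ball gives
$$\mathbb E\#Y=\rho\,\mathbb E|\Omega^+|\le m\,e^{O(\delta n)-v^3n/200}.$$
Hence $\#Y\le me^{-\sqrt n}$ with probability $1-o(1)$.

**A measure on test points.** Let $\pi_0=\frac1m\sum_jN(y_j,\delta^2\mathrm{Id})$, and let $\mathcal T$ be the set of test points in $\Omega^-$. We have $\mathbb E\pi_0=N(0,v\,\mathrm{Id})$ and $\pi_0(\Omega^-)=1-o(1)$. By Lemma 5(a), $\pi_0(\mathcal T)\ge\varepsilon/2$ with probability at least $\varepsilon/2-o(1)$. Moreover,
$$\mathbb E\iint_{\mathcal T^2}\mu(R_y\cap R_{y'})\,d\pi_0\,d\pi_0\le2e^{4\beta}/m .$$
Indeed, pairs drawn from the same component of $\pi_0$ have total mass $1/m$. Pairs from different components are independent $N(0,v\,\mathrm{Id})$ vectors. For these, Lemma 5(b) shows that each cut of $R_y$ lies in $R_{y'}$ with probability at most $1/m$.

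Let $\pi$ be $\pi_0$ conditioned on $\mathcal T$. With probability at least $\varepsilon/3$, the bound on $\#Y$ holds, $\pi$ has density at most $\delta^{-n}=e^{\varepsilon\Theta}$, and
$$\iint\mu(R_y\cap R_{y'})\,d\pi\,d\pi\le e^{5\beta}/m.\tag{12}$$
Fix such an outcome. From now on only $\mathcal P$ is random.

**Second moments.** Fix $y$, and apply Lemma 3 with $X_0=x_0+Y$. Split the points $y'$ with $J\ne\emptyset$ according to the interval $[\alpha\Theta,(\alpha+\varepsilon)\Theta)$, $\alpha\in\varepsilon\mathbb Z$, that contains the weight of $J$. By (G1), $\alpha\le1-40\varepsilon$. By property 3, $\ell(y,y')\le(\alpha+2\varepsilon)\Theta$. Therefore
$$\int_{J\ne\emptyset}e^{\ell(y,y')}d\pi(y')\le\sum_\alpha\exp\Big(\Big(\frac{\alpha-1}2+17\varepsilon\Big)\Theta\Big)\le e^{-\varepsilon\Theta}.\tag{13}$$
When $J=\emptyset$ we have $\ell=0$. Define
$$\mathcal N=\int\frac{\mathbf 1_{E_y}}{\mathbb P(E_y)}\,d\pi(y),\qquad q_\omega=\int\frac{\mathbf 1_{E_y}\mathbf 1\{\omega\in R_y\}}{\mathbb P(E_y)}\,d\pi(y),\qquad \mathcal Q=\sum_{\omega\in\mathcal P}q_\omega^2 .$$
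Then $\mathbb E\mathcal N=1$. Lemma 7, (12) and (13) give
$$\mathbb E\mathcal N^2\le3,\qquad \mathbb E\mathcal Q\le2e^{4\beta^2}\big(e^{5\beta}/m+e^{4\beta-\varepsilon\Theta}\big)\le Q_0:=e^{5\beta^2}/m .$$
By Paley–Zygmund and Markov, the event $\{\mathcal N\ge\frac12,\ \mathcal Q\le24Q_0\}$ has probability at least $\frac1{12}-\frac1{24}=\frac1{24}$.

**Amplification.** Let $\mathcal P$ be a configuration in this event, and let $\mathcal P'$ be any configuration with $\mathcal N(\mathcal P')=0$. For $\pi$-almost every $y$, the event $E_y$ fails for $\mathcal P'$. If it holds for $\mathcal P$, then $\mathcal P\setminus\mathcal P'$ meets $R_y$. Integrating over $y$,
$$\sum_{\omega\in\mathcal P\setminus\mathcal P'}q_\omega\ge\mathcal N(\mathcal P)\ge\tfrac12 .$$

Write the process as a union of $k$ independent Poisson processes of equal intensity. For large $k$, each has at most one point with probability as close to $1$ as we wish. So Talagrand's inequality applies with weights $q_\omega/\sqrt{24Q_0}$, on an event of probability at least $1/25$. It gives
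$$\mathbb P(\mathcal N=0)\le25\exp\Big(-\frac1{384\,Q_0}\Big)\le\exp\big(-me^{-n^{1/3}}\big).$$
By property 2, $\Omega^-\subset Y+K$ forces $\mathcal N=0$. So $Y$ is unlikely. ∎

## 8. Proof of the Theorem

Let $\Lambda=n^{-4}\mathbb Z^n$. A *sample* is a tuple $(o,y_1,\dots,y_m)$, where the $y_j$ are as in §7 and $o$ is independent and uniform in $\mathbb R^n/\Lambda$. Its law does not depend on any arrangement.

Say that $K$ *defeats* the sample if $\Omega^-\subset Y+K$ for some unlikely set $Y\subset(\Lambda-o)\cap\Omega^+$. The set $(\Lambda-o)\cap\Omega^+$ has at most $e^{n^2}$ points. So each sample is defeated with probability at most
$$\exp\big(2n^2me^{-\sqrt n}\big)\exp\big(-me^{-n^{1/3}}\big)\le e^{-n}.$$
By Fubini and Markov, the probability that $K$ defeats at least an $\varepsilon/4$ fraction of the samples is at most $4e^{-n}/\varepsilon<e^{-3\beta}$. By Lemma 4, we can therefore fix a symmetric convex body $K$ such that:

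* $|K|\ge(1-\varepsilon)W$;
* $K$ contains the unit ball of $\ell_1^n$;
* $K$ defeats less than an $\varepsilon/4$ fraction of the samples.

Suppose that $\theta_T(K)<(1-43\varepsilon)\Theta$. Take a covering by translates of $(1-n^{-2})K$ with density below this value. Keep the translates that meet $[-T/2,T/2]^n$, and repeat them $T\mathbb Z^n$-periodically. For a large integer $T$, this is a periodic covering whose density is still below $(1-43\varepsilon)\Theta$.

Round its centers to $\Lambda$. Each moves by at most $n^{-3}$ in $\ell_1$ norm, hence by a vector of $n^{-2}K$. We obtain a periodic set $X\subset\Lambda$ with $X+K=\mathbb R^n$ and
$$\rho W\le\frac{(1-43\varepsilon)\Theta}{(1-\varepsilon)(1-n^{-2})^n}\le(1-41\varepsilon)\Theta .$$
So $X$ is sparse.

Choose $x_0$ and the $y_j$ as in Proposition 8, and let $o=x_0\bmod\Lambda$. This produces a sample with the correct law. The set $Y=(X-x_0)\cap\Omega^+$ lies in $\Lambda-o$. It always satisfies $\Omega^-\subset Y+K$, because $X+K=\mathbb R^n$ and $\Omega^-+K\subset\Omega^+$. By Proposition 8, it is unlikely with probability at least $\varepsilon/3$. So $K$ defeats at least an $\varepsilon/3$ fraction of the samples, a contradiction.

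Hence $\theta_T(K)\ge(1-43\varepsilon)\,n\ln n$ for all large $n$. Since $\varepsilon$ can be taken arbitrarily small, the theorem follows. ∎
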